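# The $C^2$ Lusin theorem for convex functions and convex bodies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a convex function on an open convex subset of $\mathbb R^n$, whose graph contains no line, agrees with a convex function of class $C^2$ outside a set of arbitrarily small measure. The hypothesis is necessary unless the function is already $C^2$. Likewise, the boundary of every convex body agrees with the boundary of a $C^2$ convex body outside a set of arbitrarily small area. For functions of two or more variables this was known only under local strong convexity. We also show that there is no finiteness principle for convex $C^{1,1}$ extension when $n\ge2$, which disproves a conjecture of Drake.

## 1. Introduction

Azagra, Ferrera, Gómez-Gil and Mudarra [AFGM] characterized the values and subdifferentials on an arbitrary set that come from a convex function. Their paper belongs to a programme that asks how smooth a convex extension can be. There are Whitney theorems for convex extension of jets in the classes $C^1$ and $C^{1,1}$ [AM, ALM], but the methods behind them do not reach $C^2$.

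A basic question at the $C^2$ level is whether convex data have a convex $C^2$ extension once a set of small measure is discarded. According to [ADH1], this question dates from the 1990s. The best previous results are the following.

- Alberti [Al] and Imomkulov [Im] showed that a convex function agrees outside a small set with a $C^2$ function, which need not be convex.
- Azagra and Hajłasz [AH], and Azagra, Cappello and Hajłasz [ACH], obtained convex approximants of class $C^{1,1}_{\rm loc}$. They identified lines in the graph as the obstruction.
- Azagra, Drake and Hajłasz obtained convex $C^2$ approximants for *locally strongly convex* functions [ADH1] and bodies [ADH2].
- Goldstein and Hajłasz [GH] settled the case of one variable. They state as open the case of convex functions of $n\ge2$ variables whose graph contains no line.

We solve the problem in full. We write $|A|$ for Lebesgue measure.

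**Theorem 1.** *Let $U\subset\mathbb R^n$ be open and convex, and let $u:U\to\mathbb R$ be a convex function whose graph contains no line. For every $\varepsilon>0$ there is a convex function $v\in C^2(U)$ such that*
$$|\{x\in U: v(x)\ne u(x)\}|<\varepsilon\qquad\text{and}\qquad u\le v\le u+\varepsilon .$$

The hypothesis is automatic when $U$ is bounded. It is also necessary unless $u\in C^2(U)$, as observed in [AH, ACH]. Indeed, if the graph contains a line, then $U$ is a union of parallel lines on which $u$ is affine. Suppose $v$ is convex and $|\{u\ne v\}|<\infty$. On almost every such line, $v-u$ is convex and vanishes outside a set of finite length. Hence $v=u$.

**Corollary 2.** *Let $u:U\to\mathbb R$ be any convex function on an open convex set, and let $A\subset U$ be measurable with $|A|<\infty$. For every $\varepsilon>0$ there is a convex $v\in C^2(\mathbb R^n)$ such that $u=v$ and $\partial u=\{\nabla v\}$ on $A$, outside a set of measure less than $\varepsilon$.*

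In particular, data on a set of finite measure that satisfy the conditions of [AFGM, Theorem 1.1] have a convex $C^2$ extension after an arbitrarily small set is removed.

**Corollary 3.** *Let $W\subset\mathbb R^n$ be a closed convex set that contains no line, with $0\in\operatorname{int}W$. For every $\varepsilon\in(0,1)$ there is a closed convex set $W'$ with $C^2$ boundary such that*
$$(1-\varepsilon)W\subset W'\subset W\qquad\text{and}\qquad \mathcal H^{n-1}(\partial W\,\triangle\,\partial W')<\varepsilon .$$

Our second theorem concerns extension when nothing is discarded and only values are prescribed. For $C^{1,1}$ functions, the least norm of an extension is determined up to a constant by subsets of bounded cardinality. This *finiteness principle* is due to Shvartsman, and to Fefferman [Fe] in higher smoothness.

Drake [Dr] proved it for convex functions of one variable. In $\mathbb R^n$ she proved the following, for some $k(n)$: if every $k(n)$ data points have an $\eta$-strongly convex interpolant with $\operatorname{Lip}(\nabla F)\le1$, then there is a convex extension with $\operatorname{Lip}(\nabla F)\le C/\eta$. Here $\eta$-strongly convex means that $F-\frac\eta2|x|^2$ is convex. She conjectured a bound independent of $\eta$. No such bound exists.

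**Theorem 4.** *Let $n\ge2$, $k\in\mathbb N$ and $A\ge1$. There are a finite set $E\subset\mathbb R^n$, a function $f:E\to\mathbb R$ and $\eta>0$ such that:*

1. *on every subset of $E$ with at most $k$ points, $f$ agrees with an $\eta$-strongly convex $F\in C^1(\mathbb R^n)$ with $\operatorname{Lip}(\nabla F)\le1$;*
2. *$f$ has no convex extension $F\in C^1(\mathbb R^n)$ with $\operatorname{Lip}(\nabla F)\le A$.*

Theorem 4 is proved in Section 6, independently of the rest.

### Method

The proof in [ADH1] adds a series of corrections with small Hessians, and strong convexity absorbs their negative parts. We also use a series of corrections. Since nothing is available to absorb errors, every operation must preserve convexity exactly.

The key object is a Lipschitz function $r\ge0$ that specifies the scale at which to mollify $u$. It vanishes outside a set of small measure, and it dominates every scale at which $D^2u$ is irregular. In addition, $u+\lambda\max(r,s)$ is convex whenever $0<8\lambda\le s$. This last property lets us mollify at each dyadic scale separately and then take a regularized maximum over the scales.

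The construction of $r$ is modelled on Macbeath regions and the cap coverings of Ewald, Larman and Rogers [ELR] and Bárány and Larman [BL]. Regularized maxima are a standard gluing device [De, Az].

### Notation

We write $B(x,s)$ for open Euclidean balls and $B_s=B(0,s)$. Matrices carry the operator norm. Fix an even function $\rho\in C_c^\infty(B_1)$ with $\rho\ge0$ and $\int\rho=1$, and put $\rho_s=s^{-n}\rho(\cdot/s)$. A function is *coercive* if $u(x)\ge a|x|-b$ on its domain, for some $a>0$ and $b\in\mathbb R$.

If $u$ is $C^{1,1}$ near $x$, we measure the oscillation of its Hessian by
$$\omega_u(x,s)=\operatorname*{ess\,sup}_{y,y'\in B(x,s)}|D^2u(y)-D^2u(y')|,\qquad \omega_u(x)=\lim_{s\to0}\omega_u(x,s).$$

## 2. Norms adapted to a convex function

Let $u\in C^1(\mathbb R^n)$ be convex, with $u(x)\ge a|x|-b$ and $a>0$. For $z\in\mathbb R^n$ and $t>0$, consider the approximate subdifferential
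$$Q(z,t)=\{p\in\mathbb R^n:\ u(x)\ge u(z)+p\cdot(x-z)-t^2\ \text{ for all }x\}.$$
It is compact and convex, and it contains $\nabla u(z)$. Let $\bar p$ be its centroid, and define
$$\|w\|_{z,t}=t^{-2}\max_{p,q\in Q(z,t)}(p-q)\cdot w,\qquad M(z,t)=\{x:\|x-z\|_{z,t}\le\tfrac12\},$$
$$\psi_{z,t}(x)=u(x)-u(z)-\bar p\cdot(x-z)+t^2 .$$

**Lemma 5.**

(a) *$\|\cdot\|_{z,t}$ is a norm and is nonincreasing in $t$. For each compact $K$ there is $c_K>0$ such that $\|w\|_{z,t}\ge c_K|w|$ for $z\in K$ and $t\le1$.*

(b) *If $\|x-z\|_{z,t}\le1$, then $\nabla u(x)\in Q(z,t)$.*

(c) *$\psi_{z,t}(x)\ge \frac{t^2}{n+1}\|x-z\|_{z,t}$ for all $x$.*

(d) *If $t'\le t$ and $M(z',t')$ meets $M(z,t)$, then $\psi_{z,t}(z')\le4t^2$.*

*Proof.* (a) For $t'\le t$ and $\theta=(t'/t)^2$, we have
$$(1-\theta)\nabla u(z)+\theta Q(z,t)\subset Q(z,t').$$
This gives the monotonicity. If $T^2\ge u(z)+b+a|z|$, then $B_a\subset Q(z,T)$. Thus $\|w\|_{z,t}\ge 2aT^{-2}|w|$ for all $t\le T$. This proves the remaining assertions, and shows that $Q(z,t)$ has nonempty interior.

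(b) Put $w=x-z$. By continuity we may assume $\|w\|_{z,t}<1$. For $s\in[0,1]$ let
$$e(s)=u(z)-u(z+sw)+s\nabla u(z+sw)\cdot w.$$
This is the height of $u$ at $z$ above the tangent plane at $z+sw$. If $e(s)\le t^2$, then $\nabla u(z+sw)\in Q(z,t)$, and so convexity gives
$$e(s)\le s\big(\nabla u(z+sw)-\nabla u(z)\big)\cdot w\le t^2\|w\|_{z,t}<t^2 .$$
The continuous function $e$ starts at $0$ and never equals $t^2$. Hence $e(1)<t^2$, and $\nabla u(x)\in Q(z,t)$.

(c) For each $p\in Q=Q(z,t)$ we have $\psi_{z,t}(x)\ge(p-\bar p)\cdot(x-z)$. Minkowski's centroid inclusion $\bar p-Q\subset n(Q-\bar p)$ gives
$$\max_{p,q\in Q}(p-q)\cdot w\le(n+1)\max_{p\in Q}(p-\bar p)\cdot w ,$$
and (c) follows.

(d) Write $\psi=\psi_{z,t}$, and let $y=z'+w$ be a common point. Since $\psi(z)=t^2$ and $\nabla\psi=\nabla u-\bar p$, part (b) gives $\psi(y)\le\frac32t^2$. Applying (b) to $(z',t')$ gives
$$\psi(z')+\psi(z'+2w)-2\psi(y)=\int_0^1\big(\nabla u(y+sw)-\nabla u(z'+sw)\big)\cdot w\,ds\le\tfrac12t'^2 .$$
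As $\psi\ge0$, we obtain $\psi(z')\le\frac72t^2$. ∎

## 3. Reducing the oscillation of the Hessian

The following proposition is the main step.

**Proposition 6.** *Let $u\in C^{1,1}_{\rm loc}(\mathbb R^n)$ be convex and coercive, let $K$ be compact, and let $\varepsilon>0$. There is a convex $v\in C^{1,1}_{\rm loc}(\mathbb R^n)$ such that:*

(i) *$u\le v\le u+\varepsilon$ and $|\{v\ne u\}|\le\varepsilon$;*

(ii) *$\omega_v(x)\le\varepsilon$ for every $x\in\operatorname{int}K$;*

(iii) *$|D^2v(x)-D^2u(x)|\le\omega_u(x,\varepsilon)+\varepsilon$ for almost every $x$.*

By Lemma 5(a), we can fix $R$ such that
$$\{x:\|x-z\|_{z,t}\le8(n+1)\}\subset B_R\qquad(z\in K,\ t\le1).\tag{1}$$
Let $L$ be a Lipschitz constant for $\nabla u$ on $B_{R+2}$. **In this section, $C$ and $c$ denote positive constants depending only on $n$ and $L$.**

Let $z\in K$, $t\le1$ and $p\in Q(z,t)$. Testing the definition of $Q(z,t)$ at $x=z+te$ with $|e|=1$ gives $|p-\nabla u(z)|\le(1+L/2)t$. Therefore
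$$\|w\|_{z,t}\le(2+L)|w|/t\qquad(z\in K,\ t\le1).\tag{2}$$
Let $\mathcal T=\{2^{-k}:k=0,1,2,\dots\}$.

### 3.1. The scale function

**Lemma 7.** *Let $0<\delta\le\frac1{8(2+L)}$. There are a function $r:\mathbb R^n\to[0,\delta]$, a continuous matrix field $H$ on $\mathbb R^n$, and $\tau>0$ such that:*

(R1) *$r$ is $C$-Lipschitz, $\{r>0\}\subset B_R$, and $|\{r>0\}|\le\delta$;*

(R2) *$u+\lambda\max(r,s)$ is convex whenever $0<8\lambda\le s$;*

(R3) *if $z\in K$, $t\in\mathcal T$ and $r(z)/4<t\le\tau$, then $|(D^2u-H)*\rho_{\delta t}(z)|\le\delta$.*

*Proof.* Let $\tau\in\mathcal T$ with $\tau\le\delta/8$; we will choose it small. Put
$$H=D^2u*\rho_{\delta\tau},\qquad g=D^2u-H .$$

*Step 1: mollified Hessians vary slowly in the adapted norm.* We claim that, for $z\in K$, $t\le\tau$ and $\|w\|_{z,t}\le\frac14$,
$$|g*\rho_{\delta t}(z+w)-g*\rho_{\delta t}(z)|\le C\delta^{-2}\|w\|_{z,t}.\tag{3}$$
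Let $(\kappa,s)$ be either $(\rho_{\delta t},t)$ or $(\rho_{\delta t}*\rho_{\delta\tau},\tau)$. In both cases $\kappa$ is supported in $B_{2\delta s}$ and $\|D^2\kappa\|_{L^1}\le C(\delta s)^{-2}$.

For $y\in\operatorname{supp}\kappa$, (2) gives $\|y\|_{z,s}\le\frac14$. Also $\|w\|_{z,s}\le\|w\|_{z,t}\le\frac14$, because $s\ge t$. By Lemma 5(b), $\nabla u$ lies in $Q(z,s)$ along the segment from $z-y$ to $z+w-y$. Hence
$$|u(z+w-y)-u(z-y)-\nabla u(z)\cdot w|\le s^2\|w\|_{z,s}\le s^2\|w\|_{z,t}.$$
Integrating against $D^2\kappa(y)$, whose integral is zero, we get
$$|D^2(u*\kappa)(z+w)-D^2(u*\kappa)(z)|\le C\delta^{-2}\|w\|_{z,t}.$$
Since $g*\rho_{\delta t}$ is the difference of the two fields $D^2(u*\kappa)$, this proves (3).

*Step 2: bad pairs.* Call $(z,t)$ *bad* if $z\in K$, $t\in\mathcal T$, $t\le\tau$ and $|g*\rho_{\delta t}(z)|>\delta$. For a bad pair, (3) shows that $|g|*\rho_{\delta t}\ge\delta/2$ on
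$$M'=\{x:\|x-z\|_{z,t}\le c\delta^3\},$$
where $c\le\frac14$ is small. By (2), $M'+B_{\delta t}\subset M(z,t)$. Integrating over $M'$, and using $|M'|=(2c\delta^3)^n|M(z,t)|$, gives
$$|M(z,t)|\le C\delta^{-3n-1}\int_{M(z,t)}|g|.\tag{4}$$

*Step 3: selection.* For $t=\tau,\tau/2,\tau/4,\dots$ in turn, select a maximal family of bad pairs $(z,t)$ whose sets $M(z,t)$ are disjoint from one another and from those already selected. Each such family is finite, because $M(z,t)\supset B(z,ct)$ by (2).

Enumerate the selected pairs as $(z_j,t_j)$, and write $M_j=M(z_j,t_j)$ and $\psi_j=\psi_{z_j,t_j}$. Define
$$r_j=8t_j-\psi_j/t_j,\qquad r=\max\Big(0,\ \sup_j r_j\Big).$$
If there are no bad pairs, set $r=0$. Since $\psi_j\ge0$, we have $r_j\le8t_j$, and so $r\le\delta$.

If $(z,t)$ is bad, then by maximality $M(z,t)$ meets some $M_j$ with $t_j\ge t$. Lemma 5(d) gives $r(z)\ge r_j(z)\ge4t_j\ge4t$. This proves (R3).

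The function $u+\lambda\max(r,s)$ is the supremum of $u+\lambda s$ and of those functions $u+\lambda r_j$ for which $8t_j>s$. If $8\lambda\le s$, each of the latter is $(1-\lambda/t_j)u$ plus an affine function, with $\lambda<t_j$. It is therefore convex. This proves (R2).

By Lemma 5(c) and (1),
$$\{r_j>0\}\subset\{x:\|x-z_j\|_{z_j,t_j}\le8(n+1)\}\subset B_R .$$
Thus $|\{r_j>0\}|\le C|M_j|$. The sets $M_j$ are disjoint subsets of $B_R$, so (4) gives
$$|\{r>0\}|\le C\delta^{-3n-1}\int_{B_R}|D^2u-D^2u*\rho_{\delta\tau}| .$$
The right side tends to $0$ with $\tau$. We choose $\tau$ so that it is at most $\delta$.

Finally, if $r_j(x)>0$ and $|e|=1$, then
$$0\le\psi_j(x-t_je)\le8t_j^2-t_j\nabla\psi_j(x)\cdot e+\tfrac L2t_j^2 .$$
Hence $|\nabla r_j(x)|\le8+L/2$. Each $\max(r_j,0)$ is therefore $(8+L/2)$-Lipschitz, and so is $r$. This proves (R1). ∎

### 3.2. Proof of Proposition 6

Let $\delta>0$ be sufficiently small in terms of $n$, $L$ and $\varepsilon$. Take $r,H,\tau$ from Lemma 7, and set $\gamma=\delta^{3/2}$.

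*Step 1: one smooth convex function for each scale.* For $t\in\mathcal T$ define
$$q_t=2t\max(r,t/8)-t^2,\qquad V_t=(u+\gamma q_t)*\rho_{\delta t}.$$
We may assume $\gamma\le1/128$. Then $V_t$ is smooth, and it is convex by (R2). The function $q_t$ is $Ct$-Lipschitz and $\rho$ is even. So on $B_{R+1}$ we have
$$|V_t-u-\gamma q_t|\le C(\delta^2+\gamma\delta)t^2\le\gamma t^2/100,\tag{5}$$
$$|\nabla V_t-\nabla u|\le C\delta t,\qquad |D^2V_t-D^2u*\rho_{\delta t}|\le C\gamma/\delta=C\sqrt\delta .\tag{6}$$

*Step 2: the regularized maximum.* Let $(\xi_t)_{t\in\mathcal T}$ be independent random variables with a common fixed smooth density, taking values in $[-\frac1{100},\frac1{100}]$. On $B_{R+1}$ define
$$v(x)=\mathbb E\,\sup_{t\in\mathcal T}\big(V_t(x)+\gamma t^2\xi_t\big).$$
This is an average of suprema of convex functions, so it is convex.

Fix a point $x\in B_{R+1}$ and a realization of $(\xi_t)$, and write $V_t+\gamma t^2\xi_t=u+\gamma Y_t$. By (5),
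$$|Y_t-q_t|\le \frac{t^2}{50},\qquad q_t=\begin{cases}r^2-(r-t)^2,&t\le8r,\\ -\frac34t^2,&t\ge8r.\end{cases}$$
If $r(x)=0$, all $Y_t$ are negative and they tend to $0$ as $t\to0$. Hence $v(x)=u(x)$. If $r=r(x)>0$, then:

- there is $t\in\mathcal T\cap[\frac23r,\frac43r]$, and for this $t$ we have $Y_t\ge(\frac89-\frac{16}{450})r^2>\frac45r^2$;
- for $t\le r/2$, we have $Y_t\le(\frac34+\frac1{200})r^2<\frac45r^2$;
- for $2r\le t\le8r$, we have $Y_t\le2tr-\frac{49}{50}t^2\le\frac2{25}r^2$;
- for $t\ge8r$, we have $Y_t<0$.

So the supremum is attained at some $t\in(r/2,2r)$. In both cases,
$$0\le v-u\le2\gamma r^2.\tag{7}$$
In particular $v=u$ on $B_{R+1}\setminus B_R$. Extend $v$ by $u$ outside $B_{R+1}$. Convexity is a local property, so $v$ is convex on $\mathbb R^n$. Assertion (i) follows from (7) and (R1).

*Step 3: derivatives where $r>0$.* Fix $x$ with $r(x)>0$. The set $I=\mathcal T\cap(r(x)/4,4r(x))$ has at most four elements. By Step 2 and the continuity of $r$, near $x$ we have
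$$v=\Phi\big((V_t)_{t\in I}\big),\qquad\text{where}\quad\Phi(a)=\mathbb E\max_{t\in I}(a_t+\gamma t^2\xi_t),\quad a\in\mathbb R^I .$$
The function $\Phi$ is the convolution of the Lipschitz function $\max$ with a product mollifier whose widths are comparable to $\gamma r(x)^2$. So $\Phi$ is smooth and
$$|D^2\Phi|\le \frac{C}{\gamma r(x)^2}.$$
Moreover, $\Phi$ is nondecreasing in each variable and $\Phi(a+h(1,\dots,1))=\Phi(a)+h$. Its partial derivatives therefore satisfy
$$\Phi_t\ge0,\qquad\sum_t\Phi_t=1,\qquad\sum_t\Phi_{st}=0 .$$
Thus $v$ is smooth near $x$, with $\nabla v=\sum_t\Phi_t\nabla V_t$ and
$$D^2v=\sum_t\Phi_tD^2V_t+\sum_{s,t}\Phi_{st}\,(\nabla V_s-\nabla u)\otimes(\nabla V_t-\nabla u).$$
By (6), the last sum has norm at most $C\delta^2/\gamma=C\sqrt\delta$. We conclude that
$$|\nabla v(x)-\nabla u(x)|\le Cr(x),\qquad \Big|D^2v(x)-\sum_{t\in I}\Phi_t\,(D^2u*\rho_{\delta t})(x)\Big|\le C\sqrt\delta .\tag{8}$$
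In particular, $|D^2v|\le C$ on $\{r>0\}$.

*Step 4: regularity across $\{r=0\}$.* By (7) and the Lipschitz bound on $r$, the function $v-u$ is differentiable with zero gradient at every zero of $r$. So $|\nabla(v-u)|\le Cr$ everywhere.

On a segment $[x,y]$ contained in $\{r>0\}$, the map $\nabla(v-u)$ is $C$-Lipschitz by Step 3. For any other segment we have $r(x)+r(y)\le C|x-y|$. Hence $\nabla(v-u)$ is Lipschitz on $\mathbb R^n$, and $v\in C^{1,1}_{\rm loc}$. A Lipschitz map has zero derivative almost everywhere on its zero set, so
$$D^2v=D^2u\quad\text{almost everywhere on }\{r=0\}.\tag{9}$$

*Step 5: conclusion.* The mollification radii in (8) are at most $\delta\le\varepsilon$. Thus (8), used at Lebesgue points of $D^2u$, and (9) give (iii).

For (ii), let $x_0\in\operatorname{int}K$. If $r(x_0)>0$, then $\omega_v(x_0)=0$ by Step 3. Suppose $r(x_0)=0$. All $x$ close enough to $x_0$ satisfy $x\in K$ and $4r(x)\le\tau$. There are two cases for such $x$.

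- If $r(x)>0$, then (R3) applies to every $t\in I$. These scales tend to $0$ as $x\to x_0$. By (8) and the continuity of $H$,
$$|D^2v(x)-H(x_0)|\le C\sqrt\delta+o(1)\qquad(x\to x_0).$$
- For almost every $x$ with $r(x)=0$, letting $t\to0$ in (R3) and using (9) gives $|D^2v(x)-H(x)|\le\delta$.

Hence $\omega_v(x_0)\le C\sqrt\delta\le\varepsilon$. ∎

## 4. Proof of Theorem 1

We need a relative form of the $C^{1,1}_{\rm loc}$ theorem of [AH]. The convex envelope argument in its proof follows Kirchheim and Kristensen [KK].

**Lemma 8.** *Let $u:\mathbb R^n\to\mathbb R$ be convex, Lipschitz and coercive. Suppose that $u$ is $C^{1,1}$ near a compact set $K$, which may be empty. For every $\varepsilon>0$ there is a convex $\hat u\in C^{1,1}_{\rm loc}(\mathbb R^n)$ with*
$$u\le\hat u\le u+\varepsilon,\qquad|\{\hat u\ne u\}|\le\varepsilon,\qquad \hat u=u\ \text{ on }K .$$

*Proof.* Let $\Lambda=\operatorname{Lip}(u)$. Let $u^N$ be the infimum of all majorants of $u$ of the form $N|x|^2$ plus an affine function. Then $u^N-N|x|^2$ is concave. Since $u(x)\le u(y)+\frac{\Lambda^2}{4N}+N|x-y|^2$, we have $u\le u^N\le u+\frac{\Lambda^2}{4N}$.

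Moreover, $u^N=u$ on the closed set
$$A_N=\{y:\ \text{for some }p,\ \ u(x)\le u(y)+p\cdot(x-y)+N|x-y|^2\ \text{ for all }x\}.$$
These sets increase with $N$. Because $u$ is Lipschitz, they contain $K$ for large $N$, and by Alexandrov's theorem their union has full measure.

Take a locally finite smooth partition of unity $(\chi_j)_{j\ge1}$ with compact supports. Choose $N_j\ge\Lambda^2/\varepsilon$ so that $K\subset A_{N_j}$ and $|\operatorname{supp}\chi_j\setminus A_{N_j}|\le2^{-j}\varepsilon$. Put $\phi=\sum_j\chi_ju^{N_j}$. Then $u\le\phi\le u+\varepsilon$, $\phi=u$ on $K$, and $|\{\phi\ne u\}|\le\varepsilon$.

Multiplication by a nonnegative smooth function preserves local semiconcavity. Hence
$$\phi(x+y)+\phi(x-y)-2\phi(x)\le C_S|y|^2\qquad(|x|,|y|\le S)\tag{10}$$
for each $S$, with some constant $C_S$.

Let $\hat u$ be the convex envelope of $\phi$. Then $u\le\hat u\le\phi$, so only its regularity remains to be proved. Let $x$ range over a bounded set, and let $0<\eta<1$. By Carathéodory's theorem, $x$ is a convex combination $\sum_{i=0}^n\lambda_ix_i$ with
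$$\sum_i\lambda_i\phi(x_i)\le\hat u(x)+\eta,\qquad\lambda_0\ge\tfrac1{n+1}.$$
Since $\phi\ge a|\cdot|-b$, we have $\lambda_0a|x_0|\le\hat u(x)+b+1$. So $x_0$ stays in a bounded set. For $|y|\le1$, replace $x_0$ by $x_0\pm y/\lambda_0$ and apply (10). This gives
$$0\le\hat u(x+y)+\hat u(x-y)-2\hat u(x)\le C'|y|^2+2\eta ,$$
with $C'$ independent of $x$, $y$ and $\eta$. Letting $\eta\to0$ shows that the distributional Hessian of $\hat u$ is locally bounded. ∎

*Proof of Theorem 1.*

*Step 1: reduction to coercive $u$.* Let $u^*(p)=\sup_{x\in U}(p\cdot x-u(x))$. Suppose the convex set $\{u^*<\infty\}$ lies in a hyperplane $\{p\cdot e=c\}$. Then $u^{**}(x+se)=u^{**}(x)+sc$ for all $x$ and $s$. Since $u^{**}=u$ on $U$ and $u^{**}=+\infty$ outside $\overline U$, the graph of $u$ contains a line, contrary to hypothesis.

So $\{u^*<\infty\}$ has an interior point $p_0$, and $u^*\le b$ on some ball $B(p_0,a)$. This says that $u(x)-p_0\cdot x\ge a|x|-b$. After subtracting a linear function, we may assume $u\ge a|x|-b$ on $U$.

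*Step 2: iteration.* Exhaust $U$ by compact sets $K_k$, with $K_0=\emptyset$ and $K_k\subset\operatorname{int}K_{k+1}$. Put $\varepsilon_k=2^{-k-1}\varepsilon$ and $u_0=u$. We construct convex functions $u_k$ on $U$ such that:

(a) $u_k$ is $C^{1,1}$ near $K_k$, and $\omega_{u_k}(x)<\varepsilon_k$ for $x\in K_k$;

(b) $0\le u_{k+1}-u_k\le\varepsilon_{k+1}$ and $|\{u_{k+1}\ne u_k\}|\le\varepsilon_{k+1}$;

(c) $|D^2u_{k+1}-D^2u_k|\le2\varepsilon_k$ almost everywhere on $K_k$.

Suppose $u_k$ has been constructed. By (a) and compactness, there is $\sigma\in(0,\varepsilon_{k+1}/2)$ such that $K'=K_k+\overline{B_\sigma}$ lies in $U$, $u_k$ is $C^{1,1}$ near $K'$, and
$$\omega_{u_k}(x,\sigma)<\varepsilon_k\qquad(x\in K_k).\tag{11}$$
For $\Lambda\ge a$ define
$$\tilde u(x)=\inf_{y\in U}\big(u_k(y)+\Lambda|x-y|\big),\qquad x\in\mathbb R^n.\tag{12}$$
This function is convex and Lipschitz. It satisfies $\tilde u\ge a|x|-b$ on $\mathbb R^n$ and $\tilde u\le u_k$ on $U$. It equals $u_k$ wherever $u_k$ has a subgradient of norm at most $\Lambda$. Choose $\Lambda$ so large that $\tilde u=u_k$ near $K'\cup K_{k+1}$.

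Apply Lemma 8 to $\tilde u$, $K'$ and $\sigma$, obtaining $\hat u$. Then apply Proposition 6 to $\hat u$, with tolerance $\sigma$ and a compact set whose interior contains $K_{k+1}$. Call the result $\hat v$, and set
$$u_{k+1}=\max(u_k,\hat v)\quad\text{on }U .$$
We have $\tilde u\le\hat v\le\tilde u+2\sigma$ and $|\{\hat v\ne\tilde u\}|\le2\sigma$. Since $\tilde u\le u_k$, this gives (b).

Near $K_{k+1}$ we have $\hat v\ge\tilde u=u_k$, so $u_{k+1}=\hat v$ there. Proposition 6(ii) then gives (a) for $k+1$. Finally, $\hat u=u_k$ on $K'$, so Proposition 6(iii) and (11) give (c).

*Step 3: the limit.* By (b), $u_k$ converges uniformly to a convex function $v$, with $u\le v\le u+\varepsilon/2$ and $|\{v\ne u\}|\le\varepsilon/2$. By (c), the Hessians $D^2u_k$ converge in $L^\infty(K_m)$ for each $m$. Thus $v\in C^{1,1}_{\rm loc}(U)$, and for $x\in\operatorname{int}K_k$,
$$\omega_v(x)\le\varepsilon_k+4\sum_{j\ge k}\varepsilon_j .$$
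Letting $k\to\infty$ gives $\omega_v(x)=0$ at every $x\in U$. So $D^2v$ has a continuous representative, and $v\in C^2(U)$. ∎

## 5. Proofs of the corollaries

*Proof of Corollary 2.* Choose a nonempty compact convex set $K\subset U$ with $|A\setminus \operatorname{int}K|<\varepsilon/2$. Formula (12), with $u$ in place of $u_k$ and $\Lambda$ large, gives a Lipschitz convex function $\tilde u$ on $\mathbb R^n$ that equals $u$ on $K$. The function $\tilde u+\operatorname{dist}(\cdot,K)^2$ is convex and coercive. Apply Theorem 1 to it with tolerance $\varepsilon/2$, obtaining $v$.

At each point of $\operatorname{int}K$ where $v=u$, the differentiable function $v$ touches $u$ from above. So $\partial u=\{\nabla v\}$ at that point. ∎

*Proof of Corollary 3.* As in [AH, ACH], we use the Minkowski functional $\mu$ of $W$. It is convex, Lipschitz and nonnegative. If it were affine on a line, it would be constant there, and $W$ would contain a line. So Theorem 1 applies to $\mu$.

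For small $\eta\in(0,\varepsilon)$, we obtain a convex $v\in C^2(\mathbb R^n)$ with $\mu\le v\le\mu+\eta$ and $|\{v\ne\mu\}|<\eta$. By the coarea formula, there is $s\in[1,2]$ with
$$\mathcal H^{n-1}\big(\{\mu=s\}\cap\{v\ne\mu\}\big)\le\eta\operatorname{Lip}(\mu).$$
Set $W'=\{x:v(sx)\le s\}$. Then $(1-\eta)W\subset W'\subset W$. Since $v(0)<s$, the gradient of $v$ does not vanish on $\{v=s\}$, so $\partial W'$ is $C^2$. By the choice of $s$,
$$\mathcal H^{n-1}(\partial W\setminus\partial W')\le\eta\operatorname{Lip}(\mu).$$

Now let $y\in\partial W'\setminus\partial W$, and let $\nu$ be the outer normal to $W'$ at $y$. The function $x\cdot\nu$ is bounded above on $W'$, and hence on $W$. So the ray from $y$ in direction $\nu$ meets $\partial W\setminus\partial W'$, at a point whose nearest point in $W'$ is $y$.

The nearest-point projection onto $W'$ is $1$-Lipschitz. Therefore
$$\mathcal H^{n-1}(\partial W'\setminus\partial W)\le\mathcal H^{n-1}(\partial W\setminus\partial W').$$
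It suffices to take $2\eta\operatorname{Lip}(\mu)<\varepsilon$. ∎

## 6. Proof of Theorem 4

We use the following criterion [ALM, Theorem 2.4]; for finite sets see also [THG]. Let $f:S\to\mathbb R$ and $g:S\to\mathbb R^n$, where $S\subset\mathbb R^n$. There is a convex $F\in C^1(\mathbb R^n)$ with $F=f$ and $\nabla F=g$ on $S$ and $\operatorname{Lip}(\nabla F)\le\Lambda$ if and only if
$$|g(x)-g(y)|^2\le2\Lambda\big(f(y)-f(x)-g(x)\cdot(y-x)\big)\qquad(x,y\in S).\tag{13}$$

We first work in $\mathbb R^2$. Put $N=k+2$ and $D=2N+2$. For small $\lambda>0$ and $0\le i\le N$, set
$$x_i=(i,i^2),\qquad e_i=(2i+1-\lambda,\,-1),\qquad\alpha=D^2\lambda^2,\qquad\beta=\lambda/8 .$$
Then $|e_i|\le D$ and $\alpha\le\beta$. With $d=j-i$, we have
$$e_i\cdot(x_i-x_j)=d(d-1+\lambda).\tag{14}$$
This equals $\lambda$ if $j=i+1$, and exceeds $1$ for every other $j\ne i$.

*Step 1: an obstruction along the whole chain.* We claim that, for $\lambda$ small enough, no convex $F$ with $\operatorname{Lip}(\nabla F)\le A$ satisfies
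$$F(x_i)=0,\quad\nabla F(x_i)=c_ie_i\quad(0\le i\le N),\qquad c_i\in\mathbb R,\quad c_0=\alpha,\quad c_N=\beta.\tag{15}$$
Indeed, apply (13) to $x_i$ and $x_{i+1}$, keeping only the second coordinates on the left. By (14),
$$(c_{i+1}-c_i)^2\le2A\lambda c_i .$$
The numbers $s_i=c_i/\lambda$ are thus nonnegative and satisfy
$$s_{i+1}\le s_i+\sqrt{2As_i},\qquad s_0=D^2\lambda,\qquad s_N=\tfrac18 .$$
The map $s\mapsto s+\sqrt{2As}$ is increasing, and its $N$th iterate tends to $0$ as $s\to0$. This is a contradiction for small $\lambda$. Fix such a $\lambda$.

*Step 2: the data.* Let $e_i^\perp$ be $e_i$ rotated through a right angle. For small $h>0$, define disjoint clusters
$$E_i=\{x_i,\ x_i+he_i^\perp\}\quad(0<i<N),\qquad E_i=\{x_i,\ x_i+he_i^\perp,\ x_i+he_i\}\quad(i=0,N),$$
and let $E$ be their union. Let $f_0$ vanish on $E$, except that
$$f_0(x_0+he_0)=h\alpha|e_0|^2,\qquad f_0(x_N+he_N)=h\beta|e_N|^2 .$$
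View $E$ as a subset of $\mathbb R^2\times\{0\}\subset\mathbb R^n$. Set $f=f_0+\frac h2|x|^2$ and $\eta=h$.

*Step 3: small subsets extend.* A set of at most $k$ points misses some cluster $E_m$ with $0<m<N$. Put $c_i=\alpha$ for $i<m$ and $c_i=\beta$ for $i>m$. Define $g=c_ie_i$ on $E_i$ for $i\ne m$. We check (13) for $(f_0,g)$ on $E\setminus E_m$, with $\Lambda=\frac12$.

Within a cluster, both sides vanish. For different clusters, it is enough to check strict inequality at $h=0$, that is,
$$|c_ie_i-c_je_j|^2<c_i\,e_i\cdot(x_i-x_j).$$
If $j=i+1$, then $c_i=c_j$, and this reads $4c_i^2<c_i\lambda$, which holds. Otherwise the left side is at most $4\beta^2D^2<\alpha$, while the right side exceeds $\alpha$ by (14).

So for all small $h$ and all $m$, the restriction of $f_0$ to $E\setminus E_m$ has a convex extension to $\mathbb R^2$ with $\frac12$-Lipschitz gradient. Compose it with the projection $\mathbb R^n\to\mathbb R^2$ and add $\frac h2|x|^2$. For $h\le\frac12$ this proves assertion 1.

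*Step 4: the whole set does not extend.* Suppose that, along a sequence $h\to0$, the function $f$ has convex extensions $F_h$ with $\operatorname{Lip}(\nabla F_h)\le A$. Restrict them to $\mathbb R^2$. Then $F_h(x_i)\to0$, and Taylor's inequality within each cluster gives
$$\nabla F_h(x_i)\cdot e_i^\perp\to0,\qquad\nabla F_h(x_0)\to\alpha e_0,\qquad\nabla F_h(x_N)\to\beta e_N .$$
By the Arzelà–Ascoli theorem, a subsequence converges in $C^1_{\rm loc}$ to a convex $F$ that satisfies (15) and $\operatorname{Lip}(\nabla F)\le A$. This contradicts Step 1. Hence assertion 2 holds for all small $h$. ∎
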